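\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\BMO}{\mathrm{BMO}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Weighted estimates imply sparse domination}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to the principle that sparse bounds give weighted inequalities. A sublinear operator on a doubling metric measure space is bounded on $L^p(w)$ for $w\in A_{p/p_0}\cap RH_{(q_0/p)'}$, with norm controlled by the characteristic, if and only if it has sparse bounds for all exponents strictly between $p_0$ and $q_0$. When $q_0>2$ this is also equivalent to quadratic sparse domination. No kernel, semigroup or off-diagonal estimate is assumed. For fixed exponents we characterise sparse domination exactly, and we show that Lerner's sufficient condition is necessary. As applications, sparse bounds interpolate, and the $L^2$-bounded operators with a sparse bound form an inverse-closed algebra.
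\end{abstract}

\maketitle

\section{Introduction}

Since Lerner's proof of the $A_2$ theorem \cite{Le1}, sparse domination has become the main route to quantitative weighted inequalities. Lacey \cite{La} and Lerner \cite{Le2} reduced the construction of a sparse family to weak type estimates for the operator and for a maximal truncation of it. This scheme has been refined many times \cite{Le3,LO,Lo,LLO}, and sparse bounds are now known for rough singular integrals \cite{CCDO} and for large classes of multi-scale operators \cite{BRS}.

For non-integral operators, such as the Riesz transform and the square functions of $L=-\operatorname{div}A\nabla$, the weighted theory came first. Auscher and Martell \cite{AM1,AM3} proved estimates in a limited range $p_0<p<q_0$, for weights in $A_{p/p_0}\cap RH_{(q_0/p)'}$. Bernicot, Frey and Petermichl \cite{BFP} then found a sparse form adapted to this range. Bailey, Brocchi and Reguera \cite{BBR} obtained a stronger, quadratic form for square functions. They assume off-diagonal bounds, cancellation with respect to a semigroup, a Cotlar type inequality and a growth condition on the measure. For weak type estimates in this circle of ideas, including the necessity of a logarithm for the dyadic square function, see \cite{FN,MRR,Os}.

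In these works the sparse bound is extracted from the structure of the operator, and the weighted estimates follow from it. We ask whether the sparse bound really says more than the weighted estimates do. We show that, away from the endpoint exponents, it does not: the two are equivalent for every sublinear operator. Necessary conditions for sparse bounds appear in \cite{CCDO,FN,BRS}, and in \cite{BRS} they nearly match sufficient ones for multi-scale operators. We know of no earlier converse for general operators.

Throughout, $(M,d)$ is a metric space and $\mu$ is a Borel regular doubling measure, positive and finite on balls. We write $|E|=\mu(E)$ and
\[
\av{f}_{r,B}=\Big(\frac1{|B|}\int_B|f|^r\Big)^{1/r},\qquad
\M_rf(x)=\sup_{B\ni x}\av{f}_{r,B},\qquad \M=\M_1,
\]
with the essential supremum when $r=\infty$. Balls are open. Let $L_c^\infty$ be the space of bounded measurable functions with bounded support. An operator $T$ from $L_c^\infty$ to measurable functions is \emph{sublinear} if
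\[
|T(f+h)|\le|Tf|+|Th|,\qquad |T(cf)|=|c|\,|Tf|\qquad\text{a.e.}
\]
All estimates for $T$ refer to $f\in L_c^\infty$. As in \cite{BBR}, we put $s^*=(s/2)'$.

\begin{definition}
A countable family $\Sp$ of balls is \emph{$\eta$-sparse} if there are disjoint sets $E_B\subset B$ with $|E_B|\ge\eta|B|$. Let $1\le r<s\le\infty$. We say that $T$ has an \emph{$(r,s)$ sparse bound} if there are $C,\eta>0$ such that for all $f,g\in L_c^\infty$ some $\eta$-sparse family satisfies
\[
\int|Tf|\,|g|\le C\sum_{B\in\Sp}\av{f}_{r,B}\av{g}_{s',B}|B|.
\]
For $s>2$, a \emph{quadratic $(r,s)$ sparse bound} is defined in the same way with the inequality
\[
\int|Tf|^2|g|\le C\sum_{B\in\Sp}\av{f}_{r,B}^2\av{g}_{s^*,B}|B|.
\]
\end{definition}

These are the forms of \cite{BFP} and \cite{BBR}, written with balls in place of dilated dyadic cubes. The characteristic of a weight $w\in A_q\cap RH_m$ is $[w]_{A_q}[w]_{RH_m}$, where $RH_1$ imposes no condition. An estimate holds \emph{uniformly} on such a class if, for every $K$, its constant is bounded over the weights of characteristic at most $K$.

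\begin{theorem}\label{t:main}
Let $1\le p_0<p<q_0\le\infty$ and let $T$ be sublinear. The following are equivalent.
\begin{enumerate}
\item[(a)] $T$ is bounded on $L^p(w)$, uniformly for $w\in A_{p/p_0}\cap RH_{(q_0/p)'}$.
\item[(b)] $T$ has an $(r,s)$ sparse bound whenever $p_0<r<s<q_0$.
\end{enumerate}
If $q_0>2$, they are also equivalent to:
\begin{enumerate}
\item[(c)] $T$ has a quadratic $(r,s)$ sparse bound whenever $p_0<r<s<q_0$ and $s>2$.
\end{enumerate}
\end{theorem}

For example, $T$ is uniformly bounded on $L^2(w)$ for $w\in A_2$ if and only if it has an $(r,s)$ sparse bound for all $1<r<s<\infty$. The lower endpoint is detected by weighted weak type estimates.

\begin{theorem}\label{t:end}
Let $1\le p_0<q_0\le\infty$. A sublinear operator $T$ maps $L^{p_0}(w)$ to $L^{p_0,\infty}(w)$, uniformly for $w\in A_1\cap RH_{(q_0/p_0)'}$, if and only if it has a $(p_0,s)$ sparse bound for every $s\in(p_0,q_0)$.
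\end{theorem}

In both theorems the passage from sparse bounds to weights is known \cite{BFP,FN}. The converses come from a characterisation at fixed exponents. It involves Lerner's grand maximal function \cite{Le2,Le3},
\[
T_s^*f(x)=\sup_{B\ni x}\av{T(f\one_{M\setminus2B})}_{s,B}.
\]

\begin{theorem}\label{t:char}
Let $1\le r<s\le\infty$ and let $T$ be sublinear. The following are equivalent.
\begin{enumerate}
\item[(i)] $T$ has an $(r,s)$ sparse bound.
\item[(ii)] $T$ and $T_s^*$ are of weak type $(r,r)$.
\item[(iii)] There are $C,\eta>0$ with the following property. For each $f$ there are an $\eta$-sparse family $\Sp$ and functions $a_B\ge0$, vanishing outside $B$, such that
\[
|Tf|\le\sum_{B\in\Sp}a_B\quad\text{a.e.},\qquad \av{a_B}_{s,B}\le C\av{f}_{r,B}.
\]
\end{enumerate}
If $s<\infty$, they are also equivalent to:
\begin{enumerate}
\item[(iv)] There is $C$ such that, for all $f$ and all $\lambda>0$,
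\begin{equation}\label{e:star}
\int_{\{\M_rf\le\lambda\}}|Tf|^s\le C\lambda^{s-r}\|f\|_r^r.
\end{equation}
\end{enumerate}
If $1<r<s<\infty$, they are also equivalent to:
\begin{enumerate}
\item[(v)] $\int|Tf|\,|g|\le C\int\M_rf\,\M_{s'}g$ for all $f,g\in L_c^\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
The implications (ii)$\Rightarrow$(iii)$\Rightarrow$(i) are Lerner's argument \cite{Le2,Le3}, carried out on doubling spaces by Lorist \cite{Lo}. The weak type of $T$ under (i) is also known \cite{CCDO,FN}. The new point is that each of (i), (iv) and (v) controls $T_s^*$, so Lerner's criterion applies to every operator that has a sparse bound at all. For $s=\infty$, condition (iii) is the pointwise estimate $|Tf|\le C\sum_B\av{f}_{r,B}\one_B$.
\end{remark}

The difficulty with $T_s^*$ is that it applies $T$ to a different function on each ball. The usual remedy is a Cotlar type inequality, which needs some regularity of $T$. We instead remove the doubles of a random half of the relevant balls from the support of $f$, all at once. The resulting function is admissible in \eqref{e:star} on every selected ball, and each individual truncation is a combination of three such functions. The random selection is borrowed from decoupling arguments for bilinear sums, as in \cite{BT}.

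\subsection*{Structure of the paper}
Section 2 collects facts on dyadic cubes, maximal functions and weights. Section 3 contains applications, which are not used later. In Section 4 we bound the grand maximal function. Theorem \ref{t:char} is proved in Section 5, and Theorems \ref{t:main} and \ref{t:end} in Section 6. Section 7 shows that the endpoints excluded from these theorems cannot be included.

\section{Preliminaries}

Implicit constants may depend on the exponents, on the doubling constant and on the constants in the hypotheses. The space $M$ is separable, so any union of balls is an increasing limit of finite subunions. We use Vitali's lemma in the following form: a finite family of balls has a disjoint subfamily whose triples cover its union.

\subsection{Dyadic cubes}
By \cite{HK} there are $\delta\in(0,1)$, $0<c_0\le C_0$, and nested partitions of $M$ into Borel \emph{cubes} $Q$ of side $\ell(Q)=\delta^k$, $k\in\mathbb Z$, such that
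\[
B(z_Q,c_0\ell(Q))\subset Q\subset B(z_Q,C_0\ell(Q)).
\]
A cube is understood together with its generation. There is a constant $D$ such that the parent of any cube $P$ has measure at most $D|P|$.

Fix $\kappa\ge C_0/(1-\delta)$ with $2\kappa\delta\ge2C_0+1$, and put $B_Q=B(z_Q,\kappa\ell(Q))$. Then $Q\subset B_Q$ and $|2B_Q|\simeq|Q|$. Moreover $2B_P\subset2B_Q$ whenever $P$ is a descendant of $Q$.

The next fact is standard; compare \cite{Lo}.

\begin{lemma}\label{l:part}
For each bounded nonempty set $X$ there is a partition of $M$ into cubes $Q$ with $X\subset2B_Q$.
\end{lemma}

\begin{proof}
For $x\in M$, let $Q(x)$ be the smallest cube containing $x$ with $\ell(Q)\ge1$ and $X\subset2B_Q$. Suppose that $\ell=\ell(Q(x))>1$, and let $Q'$ be the child of $Q(x)$ containing $x$. Some $z\in X$ lies outside $2B_{Q'}$. Hence $d(y,z)\ge(2\kappa\delta-2C_0)\ell\ge\ell$ for all $y\in Q(x)$. So the cubes $Q(x)$ that contain a given point have bounded side. The maximal ones form the required partition.
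\end{proof}

\subsection{Maximal functions}
If a ball $B'$ meets both $B$ and $M\setminus2B$, its radius exceeds half that of $B$. Therefore
\begin{equation}\label{e:geom}
B'\cap B\ne\emptyset\ \text{ and }\ B'\not\subset2B\quad\Longrightarrow\quad B\subset5B'.
\end{equation}
By doubling, it follows that
\begin{equation}\label{e:far}
\sup_B\M_r(f\one_{M\setminus2B})\lesssim\inf_B\M_rf.
\end{equation}

\begin{lemma}\label{l:trunc}
Let $1\le r<s<\infty$, $0<a<s$ and $m=(s/a)'$. Then
\[
\int\min(\lambda,\M_rf)^a\,\M_mg\lesssim\big(\lambda^{s-r}\|f\|_r^r\big)^{a/s}\|g\|_m.
\]
\end{lemma}

\begin{proof}
Since $m>1$ and $\M_m$ is of weak type $(m,m)$, Kolmogorov's inequality gives $\int_U\M_mg\lesssim|U|^{a/s}\|g\|_m$ for every measurable $U$. The left side of the claim is therefore at most a multiple of
\[
\|g\|_m\int_0^\lambda t^{a-1}|\{\M_rf>t\}|^{a/s}\,dt
\lesssim\|g\|_m\|f\|_r^{ar/s}\int_0^\lambda t^{a(1-r/s)-1}\,dt.\qedhere
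\]
\end{proof}

Suppose that $g$ vanishes outside $\{\M_rf\le\lambda\}$. A ball on which $g$ is not zero then has $\av{f}_{r,B}\le\lambda$. Using the disjoint sets $E_B$, we obtain for every $\eta$-sparse family, every $a>0$ and every $m\ge1$,
\begin{equation}\label{e:sptrunc}
\sum_{B\in\Sp}\av{f}_{r,B}^a\av{g}_{m,B}|B|\le\frac1\eta\int\min(\lambda,\M_rf)^a\,\M_mg.
\end{equation}
With $\lambda=\infty$ this holds for all $g$.

\begin{lemma}\label{l:cover}
Let $g\in L_c^\infty$, $m\ge1$ and $u,v\ge0$. Suppose that $\int_{3B}u\le\int_Bv$ for every ball $B$ on which $g$ is not a.e.\ zero. Then $\int u\,\M_mg\le\int v\,\M_mg$.
\end{lemma}

\begin{proof}
For $t>0$, the set $U_t=\{\M_mg>t\}$ is a union of such balls. Vitali's lemma shows that the integral of $u$ over any finite subunion is at most $\int_{U_t}v$. Hence $\int_{U_t}u\le\int_{U_t}v$. Integrate in $t$.
\end{proof}

\subsection{Weight classes}
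We use the following standard facts on doubling spaces; see \cite{ST,AM1}. Their constants depend on a weight only through its characteristic.

\begin{enumerate}
\item[(W1)] If $w\in A_q\cap RH_m$ with $1\le q,m<\infty$, then $w\in RH_{m+\varepsilon}$ for some $\varepsilon>0$. If $q>1$, then also $w\in A_{q-\varepsilon}$.
\item[(W2)] Let $1\le r<p<s\le\infty$. If $w\in A_{p/r}$, then $\M_r$ is bounded on $L^p(w)$. If $w\in A_p\cap RH_{(s/p)'}$, then $w^{1-p'}\in A_{p'/s'}$, so $\M_{s'}$ is bounded on $L^{p'}(w^{1-p'})$. If $w\in A_1$, then $\M_r$ maps $L^r(w)$ to $L^{r,\infty}(w)$.
\item[(W3)] (Coifman--Rochberg \cite{CR}.) If $h$ is bounded and not a.e.\ zero, and $0<\theta<1$, then $[(\M h)^\theta]_{A_1}\le C_\theta$. In particular $\|\log\M h\|_{\BMO}\le C$.
\item[(W4)] (John--Nirenberg.) Given $1<q,m<\infty$, there is $\varepsilon>0$ such that $e^b\in A_q\cap RH_m$, with bounded characteristic, for all real $b$ with $\|b\|_{\BMO}\le\varepsilon$.
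\item[(W5)] (Extrapolation \cite[Thm.~4.9 and \S5]{AM1}.) If condition (a) of Theorem \ref{t:main} holds for one $p\in(p_0,q_0)$, it holds for all such $p$.
\end{enumerate}

\section{Applications}

\subsection{Non-integral operators}
Let $L=-\operatorname{div}A\nabla$ on $\mathbb R^n$, with $A$ bounded, complex and elliptic. In \cite{AM3}, condition (a) is proved for the functional calculus of $L$, the Riesz transform $\nabla L^{-1/2}$ and the square functions $g_L$ and $G_L$, each in its natural range. Theorem \ref{t:main} turns these inequalities into both linear and quadratic sparse bounds. Inside the open ranges, this recovers the bounds of \cite{BFP,BBR} for these operators without using their structure again. Since (a) is preserved under composition with linear operators that satisfy it, the same bounds hold for such compositions.

More generally, let $T$ satisfy (a) and let $p_0<r<2<s<q_0$. We can insert (c) into the weighted estimates for quadratic forms in \cite[Thm.~1.7 and \S6]{BBR}. For $r<p<s$ this gives
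\[
\|T\|_{L^p(w)}\lesssim\big([w]_{A_{p/r}}[w]_{RH_{(s/p)'}}\big)^{\gamma},\qquad
\gamma=\max\Big(\frac1{p-r},\frac{(s/p)'}{2s^*}\Big).
\]
So an unspecified dependence on the weight becomes a polynomial one on any slightly smaller class.

\subsection{Inverses and functional calculus}
Let $\mathfrak S$ be the set of bounded linear operators on $L^2$ that have an $(r,s)$ sparse bound for some $r<2<s$. Write $\operatorname{ad}_bT=bT-Tb$, and let $\|\cdot\|$ denote the operator norm on $L^2$.

\begin{theorem}\label{t:beals}
For a bounded linear operator $T$ on $L^2$, the following are equivalent. Here $b$ ranges over real bounded functions.
\begin{enumerate}
\item[(1)] $T\in\mathfrak S$.
\item[(2)] There are $C,\rho>0$ such that $\|e^bTe^{-b}\|\le C$ whenever $\|b\|_{\BMO}\le\rho$.
\item[(3)] There is $C$ such that $\|\operatorname{ad}_b^kT\|\le C^{k+1}k!\,\|b\|_{\BMO}^k$ for all $k\ge0$.
\end{enumerate}
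\end{theorem}

\begin{proof}
(1)$\Rightarrow$(2). Combine \eqref{e:sptrunc} for $\lambda=\infty$ with (W2), and apply (W4) to the weight $e^{2b}$.

(2)$\Leftrightarrow$(3). This is the conjugation argument of \cite{CRW}; see also \cite{BM}. The function
\[
z\mapsto e^{zb}Te^{-zb}=\sum_{k\ge0}\frac{z^k}{k!}\operatorname{ad}_b^kT
\]
is entire, and its norm depends only on $\operatorname{Re}z$. Cauchy's estimates give one implication, and summing the series gives the other.

(2)$\Rightarrow$(1). Take a small $\varepsilon>0$, and put $r=2-\varepsilon$, $s=2+\varepsilon$ and $m=s^*/2$. Let $f,h\in L_c^\infty$, with $h\ge0$ and $\|h\|_{s^*}=1$. For $\lambda,\tau>0$ define
\[
w=\big(\lambda^r+\M|f|^r\big)^{1-s/r},\qquad W=w^{2/s}\big(\tau+\M h^m\big)^{1/m}.
\]
The function $\log W$ is bounded. Since $c+\M u=\M(c+u)$ for $c,u\ge0$, fact (W3) gives $\|\log W\|_{\BMO}\lesssim\varepsilon$.

Fix $\varepsilon$ so small that (2) applies to $b=\frac12\log W$. Use (2) and let $\tau\to0$. By H\"older's inequality and the $L^2$ bound for $\M$,
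\[
\int|Tf|^2w^{2/s}h\lesssim\int|f|^2w^{2/s}\M_mh\lesssim\|f\|_{L^s(w)}^2.
\]
Taking the supremum over $h$ gives $\int|Tf|^sw\lesssim\int|f|^sw\le\|f\|_r^r$. Since $w\gtrsim\lambda^{r-s}$ on $\{\M_rf\le\lambda\}$, this proves \eqref{e:star}. Theorem \ref{t:char} now gives (1).
\end{proof}

\begin{corollary}\label{c:wiener}
The set $\mathfrak S$ is an algebra closed under adjoints. If $T\in\mathfrak S$ and $\varphi$ is holomorphic near the $L^2$ spectrum of $T$, then $\varphi(T)\in\mathfrak S$. In particular, if $T\in\mathfrak S$ is invertible on $L^2$, then $T^{-1}\in\mathfrak S$.
\end{corollary}

\begin{proof}
Condition (2) is stable under sums, products and adjoints. Let $\Gamma$ be a contour that defines $\varphi(T)$, and put $T_b=e^bTe^{-b}$. By (3), $\|T_b-T\|\lesssim\|b\|_{\BMO}$ when $\|b\|_{\BMO}$ is small. For all sufficiently small $\|b\|_{\BMO}$, a Neumann series then gives $\|(z-T_b)^{-1}\|\le2\|(z-T)^{-1}\|$ on $\Gamma$. Hence
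\[
e^b\varphi(T)e^{-b}=\frac1{2\pi i}\int_\Gamma\varphi(z)(z-T_b)^{-1}\,dz
\]
is uniformly bounded, and $\varphi(T)$ satisfies (2).
\end{proof}

Calder\'on--Zygmund operators belong to $\mathfrak S$, and so do multiplications by bounded functions. Every $L^2$-invertible polynomial in such operators therefore has an inverse with a sparse bound, although the inverse need not have a Calder\'on--Zygmund kernel. One example is the Beltrami resolvent $(I-\nu\mathcal B)^{-1}$, where $\mathcal B$ is the Beurling transform and $\|\nu\|_\infty<1$. Another is the inverse of the double layer operator $\frac12I+K$ on a compact connected Lipschitz boundary \cite{CMM,Ve}.

\subsection{Interpolation}
For $r=s$, inequality \eqref{e:star} follows from boundedness on $L^r$. The next version of Stein's theorem \cite{St} thus interpolates two sparse bounds, or a sparse bound and a plain $L^p$ bound, with no loss in the exponents.

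\begin{proposition}
Let $T_z$, $0\le\operatorname{Re}z\le1$, be a bounded, weakly continuous family of linear operators on $L^2$, holomorphic in the open strip. For $j=0,1$, let $1\le r_j\le s_j<\infty$, and suppose that $T_{j+iy}$ satisfies \eqref{e:star} with exponents $(r_j,s_j)$, uniformly in $y\in\mathbb R$. Put
\[
\frac1{r_z}=\frac{1-z}{r_0}+\frac z{r_1},\qquad\frac1{s_z}=\frac{1-z}{s_0}+\frac z{s_1}.
\]
If $0<\theta<1$ and $r_\theta<s_\theta$, then $T_\theta$ has an $(r_\theta,s_\theta)$ sparse bound.
\end{proposition}

\begin{proof}
Write $r=r_\theta$ and $s=s_\theta$. By homogeneity it suffices to prove \eqref{e:star} for $\lambda=1$. Let $f,g$ be simple functions with bounded support, with $\|g\|_{s'}=1$ and $g=0$ outside $G=\{\M_rf\le1\}$. Define
\[
f_z=|f|^{r/r_z}\frac f{|f|},\qquad g_z=|g|^{s'(1-1/s_z)}\frac g{|g|},
\]
with the value $0$ where $f$, respectively $g$, vanishes.

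On the line $\operatorname{Re}z=j$ we have $|f_z|^{r_j}=|f|^r$, so $G=\{\M_{r_j}f_z\le1\}$. On the same line $\|g_z\|_{s_j'}\le1$. Hence $|\int(T_zf_z)g_z|\lesssim\|f\|_r^{r/s_j}$ there. The three lines theorem gives $\|T_\theta f\|_{L^s(G)}\lesssim\|f\|_r^{r/s}$.

For general $f\in L_c^\infty$, approximate in $L^2$ by simple functions $f_k$ with $|f_k|\le|f|$ and use Fatou's lemma. Theorem \ref{t:char} completes the proof.
\end{proof}

\section{Boundedness of the Grand Maximal Function}

Fix $1\le r<s\le\infty$ and a sublinear operator $T$. We first isolate an estimate in which $T$ acts on a single function.

\begin{definition}
We say that $T$ satisfies the \emph{separated estimate} if there are $p\in(r,\infty)$ and $C$ with the following property. Let $B_1,\dots,B_N$ be balls with pairwise disjoint doubles, and put $U=\bigcup_jB_j$. Let $h\in L_c^\infty$ vanish on every $2B_j$, and suppose that $\M_rh\le\lambda$ on $U$. Then
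\begin{equation}\label{e:sep}
\sum_j\av{Th}_{s,B_j}|B_j|\le C\big(\lambda^{p-r}\|h\|_r^r\big)^{1/p}|U|^{1/p'}.
\end{equation}
\end{definition}

\subsection{Random selection}

\begin{theorem}\label{t:max}
If $T$ satisfies the separated estimate, then $T_s^*$ is of weak type $(r,r)$.
\end{theorem}

\begin{proof}
Fix $f$ and $\lambda>0$. The set $\{\M_rf>\lambda\}$ has measure $\lesssim\lambda^{-r}\|f\|_r^r$. The rest of $\{T_s^*f>\lambda\}$ is covered by the balls $B$ such that
\begin{equation}\label{e:bad}
\av{T(f\one_{M\setminus2B})}_{s,B}>\lambda\qquad\text{and}\qquad\inf_B\M_rf\le\lambda.
\end{equation}
Apply Vitali's lemma to the doubles of finitely many such balls. It then suffices to prove
\[
V:=\sum_{j\in I}|B_j|\lesssim\lambda^{-r}\|f\|_r^r
\]
for every finite family $(B_j)_{j\in I}$ that satisfies \eqref{e:bad} and has disjoint doubles.

For $J\subset I$, put
\[
f_J=f\,\one_{M\setminus\bigcup_{j\in J}2B_j}.
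\]
If $j\in J$, then $|f_J|\le|f|\one_{M\setminus2B_j}$. So \eqref{e:far} and \eqref{e:bad} give $\M_rf_J\lesssim\lambda$ on $B_j$. The separated estimate therefore applies to $f_J$ and the balls $(B_j)_{j\in J}$. For every $J$ it gives
\begin{equation}\label{e:J}
\sum_{j\in J}\av{Tf_J}_{s,B_j}|B_j|\le R,\qquad R=C\big(\lambda^{p-r}\|f\|_r^r\big)^{1/p}V^{1/p'}.
\end{equation}

Now fix $j$ and a set $J\ni j$, and put $J'=(I\setminus J)\cup\{j\}$. We claim that
\begin{equation}\label{e:three}
f\one_{M\setminus2B_j}=f_J+f_{J'}-f_I.
\end{equation}
On $2B_j$ all four functions vanish. On $2B_i$ with $i\ne j$, exactly one of $f_J$ and $f_{J'}$ equals $f$, while the other one and $f_I$ vanish. Outside all the doubles, each of the four functions equals $f$. This proves the claim.

By \eqref{e:bad}, \eqref{e:three} and sublinearity,
\[
\lambda\le\av{Tf_J}_{s,B_j}+\av{Tf_{J'}}_{s,B_j}+\av{Tf_I}_{s,B_j}.
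\]
The map $J\mapsto J'$ permutes the $2^{\#I-1}$ subsets of $I$ that contain $j$. Averaging over these subsets gives
\[
\lambda\le\frac4{2^{\#I}}\sum_{J\ni j}\av{Tf_J}_{s,B_j}+\av{Tf_I}_{s,B_j}.
\]
Multiply by $|B_j|$, sum over $j$ and exchange the two sums. By \eqref{e:J},
\[
\lambda V\le\frac4{2^{\#I}}\sum_{J\subset I}\sum_{j\in J}\av{Tf_J}_{s,B_j}|B_j|+R\le5R.
\]
Since $V$ is finite, this yields $V\lesssim\lambda^{-r}\|f\|_r^r$.
\end{proof}

\subsection{Verifying the separated estimate}
Conditions (i)--(v) below are those of Theorem \ref{t:char}.

\begin{lemma}\label{l:star}
Let $s<\infty$. Inequality \eqref{e:star} follows from each of these hypotheses:
\begin{itemize}
\item an $(r,s)$ sparse bound;
\item a quadratic $(r,s)$ sparse bound, if $s>2$;
\item condition \textup{(v)}, if $r>1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $f\ne0$, put $G=\{\M_rf\le\lambda\}$, and let $g\in L_c^\infty$ vanish outside $G$. In the first two cases take $a=1$ and $a=2$ respectively. Then \eqref{e:sptrunc} gives
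\begin{equation}\label{e:dual}
\int|Tf|^a|g|\lesssim\int\min(\lambda,\M_rf)^a\,\M_{(s/a)'}g.
\end{equation}

In the third case, $\M_rf\in A_1$ by (W3). If $|B\cap G|>0$, it follows that
\[
\int_{3B}\M_rf\lesssim|B|\operatorname*{ess\,inf}_{3B}\M_rf\le\int_B\min(\lambda,\M_rf).
\]
So (v) and Lemma \ref{l:cover} give \eqref{e:dual} with $a=1$.

In all cases, Lemma \ref{l:trunc} and duality turn \eqref{e:dual} into \eqref{e:star}.
\end{proof}

\begin{proposition}\label{p:max}
Suppose that \textup{(i)} holds, or that $s<\infty$ and \textup{(iv)} holds. Then \textup{(ii)} holds.
\end{proposition}

\begin{proof}
Assume (iv). Then
\[
|\{|Tf|>\lambda\}|\le|\{\M_rf>\lambda\}|+\lambda^{-s}\int_{\{\M_rf\le\lambda\}}|Tf|^s\lesssim\lambda^{-r}\|f\|_r^r.
\]
H\"older's inequality and \eqref{e:star} give \eqref{e:sep} with $p=s$. So Theorem \ref{t:max} applies.

Assume (i), and fix $p\in(r,s)$. By H\"older's inequality $T$ has an $(r,p)$ sparse bound. Lemma \ref{l:star} and the display above, with $p$ in place of $s$, show that $T$ is of weak type $(r,r)$.

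It remains to check \eqref{e:sep}. By duality, its left side is the supremum of $\int|Th|\,|g|$ over bounded $g$ that vanish outside $U$ and satisfy $\av{g}_{s',B_j}\le1$ for all $j$. Apply the sparse bound to $h$ and $g$.

A ball $B'$ with a nonzero contribution meets $U$, so $\av{h}_{r,B'}\le\lambda$. It is not contained in any $2B_j$, since $h$ vanishes there. By \eqref{e:geom}, every $B_j$ that meets $B'$ lies in $5B'$. Hence
\[
\av{g}_{s',B'}\le\Big(\frac{|U\cap5B'|}{|B'|}\Big)^{1/s'}\lesssim\inf_{B'}\M_{s'}\one_U\le\inf_{B'}\M_{p'}\one_U.
\]
Using the disjoint sets $E_{B'}$ and then Lemma \ref{l:trunc}, we get
\[
\int|Th|\,|g|\lesssim\int\min(\lambda,\M_rh)\,\M_{p'}\one_U\lesssim\big(\lambda^{p-r}\|h\|_r^r\big)^{1/p}|U|^{1/p'}.
\]
This is \eqref{e:sep}, and Theorem \ref{t:max} applies again.
\end{proof}

\section{Sparse Bounds}

\subsection{Decomposition}
We prove (ii)$\Rightarrow$(iii) by Lerner's stopping time argument. The details are included because the quadratic bound uses the same family.

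Fix $f\ne0$. For a cube $Q$, put $f_Q=f\one_{2B_Q}$ and $\lambda_Q=\av{f}_{r,2B_Q}$. If $\lambda_Q=0$, then $Tf_Q=0$; we set $a_Q=0$ and stop. Otherwise let
\[
E=\big\{x\in Q:\max\big(|Tf_Q|(x),\,T_s^*f_Q(x)\big)>K\lambda_Q\big\}.
\]
By (ii), we can fix $K$, independently of $f$ and $Q$, so that $|E|\le|Q|/(4D)$.

Let $\mathcal P(Q)$ consist of the maximal descendants $P$ of $Q$ with $|P\cap E|>|P|/(2D)$. By Lebesgue differentiation, these cubes cover $E$ up to a null set. The choice of $K$ and maximality give
\[
\sum_{P\in\mathcal P(Q)}|P|\le\tfrac12|Q|,\qquad|P\cap E|\le\tfrac12|P|.
\]
Define
\[
a_Q=|Tf_Q|\,\one_{Q\setminus\bigcup P}+\sum_{P\in\mathcal P(Q)}|T(f_Q\one_{M\setminus2B_P})|\,\one_P.
\]
The first term is at most $K\lambda_Q$ a.e. Each $P$ contains a point outside $E$, so $\av{T(f_Q\one_{M\setminus2B_P})}_{s,B_P}\le K\lambda_Q$. Since $|B_P|\simeq|P|$, we obtain
\begin{equation}\label{e:atom}
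\av{a_Q}_{s,Q}\lesssim\lambda_Q.
\end{equation}
Also $f_Q\one_{2B_P}=f_P$, so sublinearity gives
\[
|Tf_Q|\,\one_Q\le a_Q+\sum_{P\in\mathcal P(Q)}|Tf_P|\,\one_P.
\]

Start from the partition of Lemma \ref{l:part} for the support of $f$, on whose cubes $f_Q=f$, and iterate. Let $\mathcal F$ be the family of all cubes obtained. For $Q\in\mathcal F$, let $N_Q(x)$ be the number of proper descendants of $Q$ in $\mathcal F$ that contain $x$. Then
\begin{equation}\label{e:depth}
|\{x\in Q:N_Q(x)\ge k\}|\le2^{-k}|Q|.
\end{equation}
So the iteration stops at almost every point, and
\begin{equation}\label{e:point}
|Tf|\le\sum_{Q\in\mathcal F}a_Q\quad\text{a.e.}
\end{equation}
The sets $Q\setminus\bigcup_{P\in\mathcal P(Q)}P$ are disjoint and have measure $\gtrsim|2B_Q|$. Thus the balls $2B_Q$, $Q\in\mathcal F$, form a sparse family, and (iii) holds.

\subsection{Proof of Theorem \ref{t:char}}
Proposition \ref{p:max} gives (i)$\Rightarrow$(ii), and we have just proved (ii)$\Rightarrow$(iii). H\"older's inequality on each ball gives (iii)$\Rightarrow$(i).

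Let $s<\infty$. Lemma \ref{l:star} gives (i)$\Rightarrow$(iv), and Proposition \ref{p:max} gives (iv)$\Rightarrow$(ii). Finally, (i)$\Rightarrow$(v) is \eqref{e:sptrunc} with $\lambda=\infty$, and for $r>1$ Lemma \ref{l:star} gives (v)$\Rightarrow$(iv). \qed

\subsection{The quadratic form}

\begin{proposition}\label{p:quad}
Let $\max(r,2)<s<s_1\le\infty$. If $T$ has an $(r,s_1)$ sparse bound, then it has a quadratic $(r,s)$ sparse bound.
\end{proposition}

\begin{proof}
By Theorem \ref{t:char} we may run the decomposition above with $s_1$ in place of $s$. Define $t$ by $1/t=2/s-2/s_1$.

At almost every $x$, the cubes of $\mathcal F$ that contain $x$ form a finite chain. Along this chain $N_Q(x)$ takes the distinct values $0,1,2,\dots$. So \eqref{e:point} and the Cauchy--Schwarz inequality give
\[
|Tf|^2\lesssim\sum_{Q\in\mathcal F}2^{N_Q/(2t)}a_Q^2.
\]
By \eqref{e:depth}, $\av{2^{N_Q/(2t)}}_{t,Q}\lesssim1$. Apply H\"older's inequality on each $Q$ with the exponents $t$, $s_1/2$ and $s^*$, and use \eqref{e:atom}. This gives
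\[
\int|Tf|^2|g|\lesssim\sum_{Q\in\mathcal F}\av{a_Q}_{s_1,Q}^2\av{g}_{s^*,Q}|Q|
\lesssim\sum_{Q\in\mathcal F}\av{f}_{r,2B_Q}^2\av{g}_{s^*,2B_Q}|2B_Q|.\qedhere
\]
\end{proof}

\section{Weighted Boundedness}

\subsection{Proof of Theorem \ref{t:end}}
Write $r=p_0$. For given $f$ and $\lambda$, put
\[
G=\{\M_rf\le\lambda\},\qquad F=\min(\lambda,\M_rf).
\]

\emph{From weights to sparse bounds.} Fix $r<s<s_1<q_0$ and put $m=(s_1/r)'$. Let $t>0$, and let $E\subset G\cap\{|Tf|>t\}$ be a bounded set of positive measure. We test the hypothesis on the weight
\[
w=\M_m\one_E.
\]
Since $m>(q_0/r)'$, fact (W3) gives $w^{(q_0/r)'}\in A_1$. Hence $w\in A_1\cap RH_{(q_0/r)'}$, with a characteristic bounded independently of $E$. As $w=1$ a.e.\ on $E$, we get
\[
t^r|E|\lesssim\int|f|^r\M_m\one_E.
\]
If a ball $B$ meets $E$, then $\av{f}_{r,3B}\le\inf_BF$, and so $\int_{3B}|f|^r\lesssim\int_BF^r$. Lemma \ref{l:cover}, followed by Lemma \ref{l:trunc} with $a=r$, gives
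\[
t^r|E|\lesssim\int F^r\M_m\one_E\lesssim\big(\lambda^{s_1-r}\|f\|_r^r\big)^{r/s_1}|E|^{1-r/s_1}.
\]
Thus $|E|\lesssim t^{-s_1}\lambda^{s_1-r}\|f\|_r^r$. Together with the hypothesis for $w=1$, this shows that
\[
|G\cap\{|Tf|>t\}|\lesssim\min\big(t^{-r},\,\lambda^{s_1-r}t^{-s_1}\big)\|f\|_r^r.
\]
Multiply by $t^{s-1}$ and integrate, splitting at $t=\lambda$. Since $r<s<s_1$, the result is \eqref{e:star}. By Theorem \ref{t:char}, $T$ has an $(r,s)$ sparse bound.

\emph{From sparse bounds to weights.} Let $w\in A_1\cap RH_{(q_0/r)'}$. By (W1) there are $r<p<s<q_0$, depending only on a bound for the characteristic, such that $w\in RH_{(s/p)'}$. By (W2),
\[
w(M\setminus G)\lesssim\lambda^{-r}\|f\|_{L^r(w)}^r,\qquad\|F\|_{L^p(w)}^p\lesssim\lambda^{p-r}\|f\|_{L^r(w)}^r.
\]
Let $E\subset G\cap\{|Tf|>\lambda\}$ be a bounded set on which $w$ is bounded. The $(r,s)$ sparse bound, \eqref{e:sptrunc} and (W2) give
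\[
\lambda w(E)\le\int|Tf|\,w\one_E\lesssim\int F\,\M_{s'}(w\one_E)\lesssim\|F\|_{L^p(w)}\,w(E)^{1/p'}.
\]
Hence $w(E)\lesssim\lambda^{-r}\|f\|_{L^r(w)}^r$. Taking the supremum over $E$ proves the weak type estimate. \qed

\subsection{Proof of Theorem \ref{t:main}}
(a)$\Rightarrow$(b). Let $p_0<r<s<q_0$. By (W5), $T$ is bounded on $L^r(w)$, uniformly for $w\in A_{r/p_0}\cap RH_{(q_0/r)'}$. This class contains $A_1\cap RH_{(q_0/r)'}$. Theorem \ref{t:end}, with $r$ in place of $p_0$, gives the $(r,s)$ sparse bound.

(b)$\Rightarrow$(a). Let $w$ have characteristic at most $K$. By (W1) there are $p_0<r<p<s<q_0$, depending only on $K$, such that $w\in A_{p/r}\cap RH_{(s/p)'}$ with controlled characteristic. By \eqref{e:sptrunc} and (W2),
\[
\int|Tf|\,|g|\lesssim\int\M_rf\,\M_{s'}g\lesssim\|f\|_{L^p(w)}\|g\|_{L^{p'}(w^{1-p'})}.
\]
Duality gives (a).

(b)$\Rightarrow$(c). Apply Proposition \ref{p:quad} with any $s_1\in(s,q_0)$.

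(c)$\Rightarrow$(b). For $s>2$, use Lemma \ref{l:star} and Theorem \ref{t:char}. Smaller values of $s$ follow by H\"older's inequality. \qed

\section{Sharpness of the Exponents}

The examples in this section are on $\mathbb R$ with Lebesgue measure.

\subsection{The endpoints in the weighted theorems}

\begin{proposition}
Let $1\le p_0<q_0\le\infty$. There is a linear operator that satisfies condition \textup{(a)} of Theorem \ref{t:main} but has no $(p_0,s)$ sparse bound and no $(r,q_0)$ sparse bound. There is also one that satisfies the conditions of Theorem \ref{t:end} but has no $(r,q_0)$ sparse bound.
\end{proposition}

\begin{proof}
On $(0,1)$ let $\phi(x)=x^{-1/p_0'}$ and $\psi(x)=x^{-1/q_0}$. Replace the power by $\log(1/x)$ when its exponent is zero, and extend both functions by zero. Put
\[
Tf=\psi\int f\phi.
\]
We have $\phi\in L^{r'}$ for $r>p_0$ and $\psi\in L^s$ for $s<q_0$. So the single ball $(0,1)$ gives an $(r,s)$ sparse bound whenever $p_0<r<s<q_0$, and (a) follows.

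Since $\phi\notin L^{p_0'}$, the operator is not of weak type $(p_0,p_0)$. Since $\psi\notin L^{q_0}$, we have $T_{q_0}^*\one_{(1/2,1)}=\infty$ on $(-\frac14,\frac14)$. Theorem \ref{t:char} therefore excludes both endpoint bounds. For the second assertion, replace $\phi$ by $\one_{(0,1)}$.
\end{proof}

\begin{remark}
The restriction $r>1$ in Theorem \ref{t:char}(v) is also needed. Take $\phi=\log(1/x)$ and $\psi=1$ on $(0,1)$. By Fubini's theorem, $\int|f|\phi\le\int_0^1\M f$. Also $\int_0^1|g|\le\M g$ on $(0,1)$. So (v) holds with $r=1$, although $T$ is not of weak type $(1,1)$.
\end{remark}

\subsection{Linear and quadratic forms}
The strict inequality $s<s_1$ in Proposition \ref{p:quad} cannot be dropped.

\begin{proposition}
For $2<s\le\infty$, there is a linear operator that has a $(1,s)$ sparse bound but has no quadratic $(r,s)$ sparse bound for any $r\in[1,s)$.
\end{proposition}

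\begin{proof}
Let $I_k=(0,2^{-k})$ and
\[
T_Nf=\sum_{k=0}^{N-1}\Big(\frac1{|I_k|}\int_{I_k}f\Big)\,2^{(N-k)/s}\,\one_{I_N}.
\]
The function $2^{(N-k)/s}\one_{I_N}$ has $L^s$ average $1$ on $I_k$, and the intervals $I_k$ are $\frac12$-sparse. So $T_N$ has a $(1,s)$ sparse bound, uniformly in $N$. The same is true of the operator $T$ that acts on each interval $(N,N+1)$, $N\ge1$, as a translate of $T_N$.

Take $f=\min(x^{-1/s},2^{N/s})\one_{(0,1)}$ and $g=\one_{I_N}$. Since $f\ge2^{k/s}$ on $I_k$ for $k\le N$, we have $T_Nf\ge N2^{N/s}$ on $I_N$. Hence
\[
\int|T_Nf|^2g\ge N^2\,2^{-N(1-2/s)}.
\]
On the other hand, $\M_rf\lesssim\min(|x|^{-1/s},2^{N/s})$ everywhere and $\M_rf\lesssim|x|^{-1/r}$ for $|x|\ge2$. Also $\M_{s^*}g\lesssim\min(1,2^{-N}/|x|)^{1-2/s}$. By \eqref{e:sptrunc}, every quadratic form over an $\eta$-sparse family is at most
\[
\frac1\eta\int(\M_rf)^2\,\M_{s^*}g\lesssim\frac N\eta\,2^{-N(1-2/s)}.
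\]
Letting $N\to\infty$ shows that $T$ has no quadratic $(r,s)$ sparse bound.
\end{proof}

Thus the quadratic bound of \cite{BBR} at the exact exponents $(p_0,q_0)$ is not a formal consequence of the linear bound of \cite{BFP}, although it becomes one after any decrease of $q_0$. We have not found an analogue of \eqref{e:star} that characterises the quadratic bound at fixed exponents.

\begin{thebibliography}{CCDO}

\bibitem[AM1]{AM1} P. Auscher and J. M. Martell, \emph{Weighted norm inequalities, off-diagonal estimates and elliptic operators. Part I: General operator theory and weights}, Adv. Math. 212 (2007), 225--276.

\bibitem[AM3]{AM3} P. Auscher and J. M. Martell, \emph{Weighted norm inequalities, off-diagonal estimates and elliptic operators. Part III: Harmonic analysis of elliptic operators}, J. Funct. Anal. 241 (2006), 703--746.

\bibitem[BBR]{BBR} J. Bailey, G. Brocchi and M. C. Reguera, \emph{Quadratic sparse domination and weighted estimates for non-integral square functions}, arXiv:2007.15928.

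\bibitem[BRS]{BRS} D. Beltran, J. Roos and A. Seeger, \emph{Multi-scale sparse domination}, Mem. Amer. Math. Soc. 298 (2024).

\bibitem[BM+]{BM} \'A. B\'enyi, J. M. Martell, K. Moen, E. Stachura and R. H. Torres, \emph{Boundedness results for commutators with BMO functions via weighted estimates: a comprehensive approach}, Math. Ann. 376 (2020), 61--102.

\bibitem[BFP]{BFP} F. Bernicot, D. Frey and S. Petermichl, \emph{Sharp weighted norm estimates beyond Calder\'on--Zygmund theory}, Anal. PDE 9 (2016), 1079--1113.

\bibitem[BT]{BT} J. Bourgain and L. Tzafriri, \emph{Invertibility of ``large'' submatrices with applications to the geometry of Banach spaces and harmonic analysis}, Israel J. Math. 57 (1987), 137--224.

\bibitem[CMM]{CMM} R. R. Coifman, A. McIntosh and Y. Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. 116 (1982), 361--387.

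\bibitem[CR]{CR} R. R. Coifman and R. Rochberg, \emph{Another characterization of BMO}, Proc. Amer. Math. Soc. 79 (1980), 249--254.

\bibitem[CRW]{CRW} R. R. Coifman, R. Rochberg and G. Weiss, \emph{Factorization theorems for Hardy spaces in several variables}, Ann. of Math. 103 (1976), 611--635.

\bibitem[CCDO]{CCDO} J. M. Conde-Alonso, A. Culiuc, F. Di Plinio and Y. Ou, \emph{A sparse domination principle for rough singular integrals}, Anal. PDE 10 (2017), 1255--1284.

\bibitem[FN]{FN} D. Frey and Z. Nieraeth, \emph{Weak and strong type $A_1$--$A_\infty$ estimates for sparsely dominated operators}, J. Geom. Anal. 29 (2019), 247--282.

\bibitem[HK]{HK} T. Hyt\"onen and A. Kairema, \emph{Systems of dyadic cubes in a doubling metric space}, Colloq. Math. 126 (2012), 1--33.

\bibitem[La]{La} M. T. Lacey, \emph{An elementary proof of the $A_2$ bound}, Israel J. Math. 217 (2017), 181--195.

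\bibitem[Le1]{Le1} A. K. Lerner, \emph{A simple proof of the $A_2$ conjecture}, Int. Math. Res. Not. (2013), 3159--3170.

\bibitem[Le2]{Le2} A. K. Lerner, \emph{On pointwise estimates involving sparse operators}, New York J. Math. 22 (2016), 341--349.

\bibitem[Le3]{Le3} A. K. Lerner, \emph{A weak type estimate for rough singular integrals}, Rev. Mat. Iberoam. 35 (2019), 1583--1602.

\bibitem[LLO]{LLO} A. K. Lerner, E. Lorist and S. Ombrosi, \emph{Operator-free sparse domination}, Forum Math. Sigma 10 (2022), e15.

\bibitem[LO]{LO} A. K. Lerner and S. Ombrosi, \emph{Some remarks on the pointwise sparse domination}, J. Geom. Anal. 30 (2020), 1011--1027.

\bibitem[Lo]{Lo} E. Lorist, \emph{On pointwise $\ell^r$-sparse domination in a space of homogeneous type}, J. Geom. Anal. 31 (2021), 9366--9405.

\bibitem[MRR]{MRR} D. Mena, M. C. Reguera and L. Roncal, \emph{Weighted weak type estimates for non-integral square functions}, arXiv:2506.14897.

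\bibitem[Os]{Os} A. Os\k{e}kowski, \emph{On the weighted weak-type constant for the dyadic square function}, arXiv:2609.14430.

\bibitem[St]{St} E. M. Stein, \emph{Interpolation of linear operators}, Trans. Amer. Math. Soc. 83 (1956), 482--492.

\bibitem[ST]{ST} J.-O. Str\"omberg and A. Torchinsky, \emph{Weighted Hardy spaces}, Lecture Notes in Math. 1381, Springer, 1989.

\bibitem[Ve]{Ve} G. Verchota, \emph{Layer potentials and regularity for the Dirichlet problem for Laplace's equation in Lipschitz domains}, J. Funct. Anal. 59 (1984), 572--611.

\end{thebibliography}

\end{document}
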